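# The adjacent vertex distinguishing edge colouring conjecture holds for large maximum degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with no isolated edge and sufficiently large maximum degree Δ has a proper edge colouring with Δ+2 colours in which adjacent vertices see different sets of colours. This is best possible. It confirms the 2002 conjecture of Zhang, Liu and Wang for large Δ, where the best previous bound was Δ+19. More generally, Δ+r+1 colours suffice to distinguish all vertices at distance at most r when the minimum degree is at least log³Δ, and this is best possible for every r. We also prove Przybyło's two conjectures on distant set distinguishing edge and total colourings.

## 1. Introduction

Graphs are finite and simple, and log is the natural logarithm. In a proper edge colouring, the *palette* S(v) of a vertex v is the set of colours on the edges at v. In a proper total colouring it also includes the colour of v. Two vertices are *distinguished* if their palettes differ.

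Let χ′_{a,r}(G) be the least number of colours in a proper edge colouring that distinguishes every two vertices at distance at most r. Let χ″_{a,r}(G) be its analogue for total colourings, and write χ′_a = χ′_{a,1}.

### Previous results

The central problem of the area is the following.

**Conjecture A** (Zhang, Liu and Wang [14]). If G has no isolated edge and has maximum degree Δ ≥ 3, then χ′_a(G) ≤ Δ+2.

Balister, Győri, Lehel and Schelp [2] proved it for bipartite graphs and for Δ = 3, and showed that χ′_a(G) ≤ Δ+O(log χ(G)). For large Δ, Hatami [8] proved the bound Δ+300, and Joret and Lochet [9] improved it to Δ+19. To my knowledge this is the best general bound known.

Przybyło proposed an extension to larger distances.

**Conjecture B** (Przybyło [12, 13]). For every r there are δ₀ and C such that every graph with minimum degree δ ≥ δ₀ satisfies χ′_{a,r}(G) ≤ Δ+C and χ″_{a,r}(G) ≤ Δ+C.

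For both parameters he proved the bound (1+o(1))Δ when δ ≥ r+2, and the bound Δ+C(ε,r) when δ ≥ εΔ. For regular graphs of large degree his edge bound is Δ+8r+206. The total case r = 1 is due to Coker and Johannson [4].

### New results

**Theorem 1.** There is Δ₀ such that every graph with no isolated edge and maximum degree Δ ≥ Δ₀ satisfies χ′_a(G) ≤ Δ+2.

**Theorem 2.** For every r ≥ 1 there is Δ₀ such that every graph with maximum degree Δ ≥ Δ₀ and minimum degree at least log³Δ satisfies χ′_{a,r}(G) ≤ Δ+r+1. For every r, equality holds for some regular graphs of arbitrarily large degree.

**Theorem 3.** For every r ≥ 1 there is δ₀ such that every graph with minimum degree at least δ₀ satisfies

χ′_{a,r}(G) ≤ Δ+r+10 and χ″_{a,r}(G) ≤ Δ+Cr,

where C is an absolute constant. In particular, Conjecture B is true.

We do not optimise Δ₀ or δ₀, and Conjecture A remains open for small Δ.

The main work is the following theorem, in which an arbitrary graph H specifies the pairs to be distinguished. We write d(v) for the degree of v in G.

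**Theorem 4.** Fix an integer r ≥ 1 and a constant K ≥ 1, and let Δ be a sufficiently large integer. Let G have maximum degree at most Δ. Let H be a graph on V(G) with maximum degree at most KΔ^r, such that every edge uv of H satisfies:

- d(u) = d(v);
- if d(u) < log³Δ, then d(u) ≥ 2 and uv is an isolated edge of H.

Then G has a proper edge colouring with Δ+r+1 colours that distinguishes the ends of every edge of H.

### Method and tools

The proofs in [8, 9, 12, 13] create randomness by giving new colours to randomly chosen edges. We create almost all of it by Kempe changes, which cost no colours. Kempe changes were used to balance palettes globally in [3]. Here we need local control. A Kempe path may be arbitrarily long, but switching it changes only two palettes, so the Local Lemma applies to one round of simultaneous random switches.

After O(log Δ) rounds the palettes are well spread (Section 3). Two vertices can still keep equal palettes, because all Kempe paths from one may end at the other. A deterministic argument separates such pairs when their degrees are not close to Δ (Section 2). All remaining conflicts are removed by giving one new colour to one matching (Section 4).

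We use Vizing's theorem, McDiarmid's bounded differences inequality, and the symmetric Local Lemma with condition ep(D+1) ≤ 1. The total colouring half of Theorem 3 also uses a result of Molloy and Reed, stated in Section 6.

Throughout, L = log³Δ, and implicit constants depend only on r and K. A *Q-colouring* is a proper edge colouring with colours from Q. A vertex *misses* the colours of Q outside its palette. A *pairing* is a set of disjoint pairs of vertices, which need not be adjacent.

## 2. Linked Kempe changes

Fix a Q-colouring and two colours α, β. Call a vertex *active* if it sees exactly one of them. The edges coloured α or β form even cycles and paths, and the ends of these paths are exactly the active vertices. Two active vertices are *opposite* if one sees α and the other sees β.

Let R be a pairing consisting of opposite pairs. Form an auxiliary multigraph on the active vertices by joining the two ends of each αβ-path and the two vertices of each pair of R. Its components are called *chains*. To *switch* a chain is to interchange α and β on all its αβ-paths.

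The auxiliary multigraph is the union of a perfect matching and a matching. Hence:

- **(K1)** A switch keeps the colouring proper. It applies the transposition (αβ) to the palettes of the vertices of the chain and changes no other palette.
- **(K2)** Every pair of R remains opposite after a switch.
- **(K3)** A chain contains at most two vertices not covered by R.

Two palettes that differ outside {α,β}, or contain different numbers of colours from {α,β}, remain different under every switch. Any other two distinct palettes belong to opposite vertices.

**Lemma 5 (separating pairs).** Let c be a Q-colouring of G, and let P be a pairing of vertices of degree at most |Q|−3. Suppose each pair of P is either distinguished by c or has the form {u,v}, where u has a neighbour x ≠ v with d(x) < |Q|. Then some Q-colouring of G distinguishes all pairs of P.

*Proof.* Let P′ be the set of pairs of P distinguished by c, and let {u,v} ∈ P∖P′, with x as in the statement. By induction it suffices to distinguish P′ and {u,v} simultaneously. Let 𝒞 be the set of Q-colourings that distinguish P′, and suppose that all of them have S(u) = S(v).

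If x lies in a pair of P′, let y be its partner and put j = 2. Otherwise put j = 1. In both cases x misses at least j colours. Choose a colouring in 𝒞 that maximises the number of colours missed by both u and x.

We claim that this number is at least j. If not, there is a colour β missed by x but not by u, and there are at least two colours α missed by u but not by x. Choose α so that, if y exists, S(x)△S(y) ≠ {α,β}. Let R consist of the opposite pairs of P′ whose palettes differ only in α and β. Switching any chain then gives a colouring in 𝒞.

The vertices u, v, x are active and not covered by R. The chain of u contains v, since otherwise switching it would distinguish them. By (K3), x lies in another chain. Switching that chain increases the number of colours missed by both u and x. This contradiction proves the claim.

Now recolour ux with a colour missed by both ends. This changes S(u) but not S(v). If y exists, we have two choices of colour, and they give different palettes at x. One of them therefore keeps S(x) ≠ S(y). We obtain a colouring in 𝒞 with S(u) ≠ S(v), a contradiction. ∎

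## 3. Shuffling palettes

Let q = |Q| be large. A *shuffle* is a sequence π₁,…,π_T, where each π_t is a set of disjoint transpositions of Q. It defines a random permutation σ of Q: in round t, perform each transposition of π_t independently with probability 1/2.

**Lemma 6.** There is a shuffle with T = ⌈5 log₂ q⌉ such that, for all A, B ⊆ Q and β ∈ Q,

$$\Big|\Pr(\beta\in\sigma(A))-\frac{|A|}{q}\Big|\le \frac{|A|}{q^2},\qquad \Pr(B\subseteq\sigma(A))\le\prod_{\gamma\in B}\Pr(\gamma\in\sigma(A)).$$

*Proof.* A round acts on the distribution of the image of a colour by averaging pairs of coordinates. Let z ∈ ℝ^Q have sum zero. Averaging z_α and z_β decreases ‖z‖² by (z_α−z_β)²/2. A uniformly random maximum matching on Q contains each pair with probability at least 1/q, and Σ_{α<β}(z_α−z_β)² = q‖z‖². So this random matching decreases ‖z‖² by at least half in expectation.

Apply this to the q vectors recording how far the distribution of the image of each colour is from uniform. Their squared norms initially sum to q−1, and we may choose each π_t so that this sum is at least halved. At the end every entry has absolute value at most q⁻². This gives the first inequality.

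The second inequality holds for every shuffle, by induction on single random transpositions (αβ). It holds initially. Let p_α and p_β be the marginal probabilities before the transposition; afterwards both equal (p_α+p_β)/2. If B contains neither α nor β, nothing changes. If it contains exactly one, average the two previous bounds. If it contains both, use p_αp_β ≤ ((p_α+p_β)/2)². ∎

Fix such a shuffle for each colour set. Let |A| = a ≥ 1, and let Q₁ ⊆ Q have size ⌊q/100⌋. For every B we have

$$\Pr(B\subseteq\sigma(A))\le(2a/q)^{|B|},\tag{1}$$

$$\Pr(|\sigma(A)\cap Q_1|\ge a/3)\le e^{-a/2},\tag{2}$$

$$\Pr(\sigma(A)\cap Q_1=B)\le e^{-\min(a,\,q-a)/1000}.\tag{3}$$

Inequality (1) is immediate. For (2), sum (1) over the subsets of Q₁ of size j = ⌈a/3⌉. The sum is at most (6e/100)^j ≤ e^{−a/2}.

For (3), we may pass to complements and assume a ≤ q/2. All marginals then lie between a/(2q) and 2/3. If |B| ≥ |Q₁|/2, the probability is at most (2/3)^{q/400}. Otherwise the event implies Q₁∖B ⊆ σ(Q∖A), which has probability at most (1−a/(2q))^{q/400}. Both bounds are at most e^{−a/1000}.

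We now transfer such estimates to actual colourings. Fix a Q-colouring c. A *test* with *support* X ⊆ V(G) is a function of a Q-colouring c′, presented as a finite sum

$$\Phi(c')=\sum_i\prod_{v\in X}f_{i,v}(S_{c'}(v)),\qquad f_{i,v}\ge0.$$

Its *weight*, with respect to c, is

$$w(\Phi)=\sum_i\prod_{v\in X}\Big(\mathbb E\big[f_{i,v}(\sigma(S_c(v)))^2\big]\Big)^{1/2}.$$

**Lemma 7 (transfer).** Suppose c distinguishes a pairing P. Consider a finite family of tests whose supports contain no paired vertex. Suppose each support has at most N vertices, and each vertex lies in the supports of at most N tests, where N ≥ 1. Then some Q-colouring c′ distinguishes P and satisfies

Φ(c′) ≤ (6qN²)^T w(Φ)

for every test Φ in the family.

*Proof.* We use a case of Finner's inequality [6]. If nonnegative functions h_v depend on independent coins, and each coin affects at most two of them, then

$$\mathbb E\prod_v h_v\le\prod_v(\mathbb E h_v^2)^{1/2}.\tag{4}$$

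This follows by integrating out one coin at a time and applying Cauchy–Schwarz.

Let σ_t be the random permutation given by rounds t+1,…,T. Define Φ_t by replacing each f_{i,v} in Φ by

$$g^t_{i,v}(A)=\big(\mathbb E[f_{i,v}(\sigma_t(A))^2]\big)^{1/2}.$$

Then Φ₀(c) = w(Φ) and Φ_T = Φ. It suffices to construct colourings c = c₀, c₁,…,c_T, all distinguishing P, such that

$$\Phi_t(c_t)\le 6qN^2\,\Phi_{t-1}(c_{t-1})\quad\text{for every test.}\tag{5}$$

Suppose c_{t−1} has been fixed. For each (αβ) ∈ π_t, form the chains using as R all pairs of P that are opposite for α and β. Switch every chain independently with probability 1/2, and call the result c_t. Different transpositions involve disjoint colours, so c_t is proper. By (K2) and the remark after (K3), it distinguishes P.

The new palette of each vertex is distributed exactly as the image of its old palette under round t of the shuffle. Hence

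$$\mathbb E\big[g^t_{i,v}(S_{c_t}(v))^2\big]=g^{t-1}_{i,v}(S_{c_{t-1}}(v))^2.$$

By (K1) and (K3), each coin affects the palettes of at most two unpaired vertices. So (4) gives 𝔼Φ_t(c_t) ≤ Φ_{t−1}(c_{t−1}). By Markov's inequality, (5) fails for a given test with probability at most 1/(6qN²).

A test depends on at most Nq/2 coins, and each coin affects at most 2N tests. Thus each failure event is mutually independent of all but at most qN² others. The Local Lemma gives an outcome satisfying (5). ∎

Say that a bad property of c′ *has weight at most w* if some test of weight at most w is at least 1 whenever the property holds. In all our applications q, N ≤ Δ^{O(1)}, so the factor in Lemma 7 is exp(O(log²Δ)). **We can therefore simultaneously avoid bad properties of weight e^{−Ω(L)}.**

Two kinds of property will recur.

**(W1)** A property of one palette that has probability p under σ has weight at most √p. The test is its indicator.

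**(W2)** Suppose each v ∈ X has a set of forbidden palettes, which contains σ(S_c(v)) with probability p_v. If t ≥ 4Σp_v, then the property "at least t vertices of X have forbidden palettes" has weight at most e^{−t/4}.

For (W2), use the test 2^{Y−t}, where Y counts the vertices with forbidden palettes. Its weight is

$$2^{-t}\prod_{v\in X}(1+3p_v)^{1/2}\le2^{-t}e^{3t/8}\le e^{-t/4}.$$

## 4. A matching that meets every conflict

The next lemma is in the spirit of Aharoni and Berger's theorem on matroids and simplicial complexes [1]. We prove it by a matroid version of Haxell's argument for independent transversals [7].

**Lemma 8.** Let G′ be a graph, and let F be a graph on a set U ⊆ V(G′) with maximum degree at most D, where D ≥ 1. Suppose some random matching of G′ leaves each vertex of U uncovered with probability at most 1/(2D). Then some matching of G′ covers at least one end of every edge of F.

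*Proof.* The subsets of U that can be covered by a matching are the independent sets of a matroid [5]. Let 𝒩 be its dual, with rank ρ. The complement in U of a base of 𝒩 can be covered by a matching. So it suffices to find a base of 𝒩 that is *stable*, meaning that it contains no edge of F.

The vertices of U left uncovered by any matching contain a base of 𝒩. Averaging over the random matching therefore gives

$$\operatorname{rank}(U\setminus W)\ge\rho-\frac{|W|}{2D}\qquad\text{for all }W\subseteq U.\tag{6}$$

Suppose the largest stable independent sets of 𝒩 have size s < ρ. For such a set I and a sequence x₁,…,x_m in U, put

- Y_i = N_F(x_i) ∩ I,
- I_i = I ∖ (Y₁ ∪ … ∪ Y_i),
- Z_i = {x₁,…,x_i} ∪ Y₁ ∪ … ∪ Y_i.

Call the sequence *admissible* if each x_i lies outside the span of I_{i−1} and has no F-neighbour in Z_{i−1}, and if Y_i ≠ ∅ for i < m. The sets Y_i are then disjoint. Call it *complete* if also m ≥ 1 and Y_m = ∅.

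An admissible sequence that is not complete, including the empty one, can be extended. Indeed, put y = Σ|Y_i| ≥ m. The set W of F-neighbours of Z_m has size at most 2Dy. By (6), rank(U∖W) ≥ ρ−y > |I_m|, so a suitable x_{m+1} exists. Since the Y_i are disjoint, every admissible sequence extends to a complete one.

Choose I and a complete sequence for which (|Y₁|,…,|Y_m|) is lexicographically least. We have x_m ∉ I, since x_m ∉ I_{m−1} and x_m is adjacent to no earlier x_i. Also I+x_m is stable. Let j ≤ m−1 be least such that x_m is outside the span of I_j. If j = 0, then I+x_m contradicts the maximality of s.

Otherwise, the unique circuit in I+x_m lies in I_{j−1}+x_m and contains some z ∈ Y_j. Replace I by the stable independent set I−z+x_m. This preserves Y₁,…,Y_{j−1} and the spans of I₀,…,I_{j−1}, and it replaces Y_j by Y_j−z. Thus x₁,…,x_j is still admissible. It extends to a lexicographically smaller complete sequence, a contradiction. ∎

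## 5. Proofs of Theorems 4, 1 and 2

### Proof of Theorem 4

Let Q be a set of q = Δ+r colours. One further colour is reserved for the last step. Partition Q into Q₁ and Q₂ with |Q₁| = ⌊q/100⌋.

Call a vertex v *low* if d(v) < L, *high* if q−d(v) < L, and *medium* otherwise. The ends of an edge of H have the same type. The low edges of H form a pairing P₀. By Vizing's theorem and Lemma 5, some Q-colouring distinguishes P₀.

**Step 1: shuffle all colours.** We claim that there is a Q-colouring c₁ that distinguishes P₀ and has the following properties.

- **(a)** Every medium vertex u sees fewer than d(u)/3 colours of Q₁ and misses fewer than (q−d(u))/3 colours of Q₁.
- **(b)** Every medium vertex u has fewer than d(u)/3 neighbours in G that see all of Q₂.
- **(c)** Every medium vertex u has at most one H-neighbour v with |(S(u)△S(v)) ∩ Q₁| ≤ 2.
- **(d)** For every high u and every B ⊆ Q₁ with |B| ≤ r, at most L^{r+1}Δ^{r−|B|} of the H-neighbours of u miss all of B.

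We bound the weight of each possible failure.

For (a), apply (2) to the palette and to its complement. By (W1), each failure has weight at most e^{−L/4}.

For (b), a low vertex never sees all of Q₂, so we omit low neighbours from the test. Every other neighbour misses some colour, and σ sends this colour into Q₁ with probability at most 1/50. By (W2) with t = d(u)/3, the weight is at most e^{−L/12}.

For (c), fix u and two distinct H-neighbours v and v′. Write B′ ≈ B if |B′△B| ≤ 2, and use the test

$$\sum_{B\subseteq Q_1}\mathbf 1[S(u)\cap Q_1=B]\;\mathbf 1[S(v)\cap Q_1\approx B]\;\mathbf 1[S(v')\cap Q_1\approx B].$$

Let p₁(B), p₂(B), p₃(B) be the probabilities of the three indicated events under σ. Each set is related by ≈ to at most q² sets. Hence Σp₁(B) = 1 and Σp₂(B) ≤ q², while (3) gives p₃(B) ≤ q²e^{−L/1000}. By Cauchy–Schwarz, the weight is

$$\sum_B\sqrt{p_1(B)p_2(B)p_3(B)}\le q^2e^{-L/2000}.$$

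For (d), inequality (1) shows that each H-neighbour of u misses all of B with probability at most (2L/q)^{|B|}. These probabilities sum to at most K(2L)^rΔ^{r−|B|}. By (W2), the weight is at most e^{−L/4}.

All supports avoid the low vertices, and we can take N = Δ^{O(1)}. Lemma 7 proves the claim.

**Step 2: separate the remaining low and medium pairs.** Let G₂ be the spanning subgraph formed by the edges with colours in Q₂. In Steps 2 and 3 we recolour only G₂, using only Q₂. Thus all sets S(v) ∩ Q₁ stay fixed.

Let P be the set of low and medium edges uv of H with S(u) ∩ Q₁ = S(v) ∩ Q₁. By (c), P is a pairing. We check the hypotheses of Lemma 5 for G₂, Q₂ and P.

Every low or medium vertex misses at least three colours of Q₂, by (a) in the medium case. The low pairs of P are already distinguished in G₂, because c₁ distinguishes P₀. By (a) and (b), a medium vertex u has more than d(u)/3 ≥ 2 neighbours in G₂ whose G₂-degree is less than |Q₂|.

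So G₂ has a Q₂-colouring that distinguishes P.

**Step 3: shuffle Q₂ again.** We apply Lemma 7 to this colouring of G₂ and the pairing P. For a high vertex u and an r-set B ⊆ Q, let X be the set of H-neighbours of u that miss all of B ∩ Q₁. Put j = |B ∩ Q₂|. By (d), |X| ≤ L^{r+1}Δ^j.

Under the shuffle of Q₂, each vertex of X misses all of B ∩ Q₂ with probability at most (2L/|Q₂|)^j. These probabilities sum to at most L^{r+1}(3L)^r. We may therefore use (W2) with t = L^{2r+2}. We obtain a Q-colouring c of G that distinguishes P and satisfies:

(∗) For every high u and every r-set B ⊆ Q, fewer than L^{2r+2} of the H-neighbours of u miss all of B.

All low and medium edges of H are now distinguished. Put D = Δ^{1/100}. We claim:

(∗∗) For every vertex u and every β ∈ S(u), at most D of the H-neighbours v of u satisfy S(u)∖{β} ⊆ S(v).

Such a v has the same degree as u, so it sees exactly one colour outside S(u)∖{β}. If u is low, it has at most one H-neighbour. If u is medium, (c) allows at most one such v. If u is high, fix r+1 colours outside S(u)∖{β}, which is possible since q = Δ+r. Each such v misses at least r of them. By (∗), there are at most (r+1)L^{2r+2} ≤ D such vertices. This proves (∗∗).

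**Step 4: use the last colour.** Let F be the graph on the high vertices formed by the edges of H that c does not distinguish. By (∗∗), F has maximum degree at most D.

Say that edges e and f of G, possibly equal, *clash* if there is uv ∈ E(H) with u ∈ e, v ∈ f and

S(u)∖{c(e)} = S(v)∖{c(f)}.

Given e, u and v, there is at most one such f. By (∗∗), every edge clashes with at most 2D edges. An edge that clashes with itself belongs to F.

Select each edge of E(G)∖E(F) independently with probability p = Δ^{−1/6}. Let G′ be the spanning subgraph formed by the selected edges that clash with no selected edge. Every vertex has expected G′-degree at most Δ^{5/6}. A high vertex has expected G′-degree at least

(Δ−L−D)·p·(1−2Dp) ≥ Δ^{5/6} − 3DΔ^{2/3}.

The G′-degree of a vertex depends on at most Δ(2D+1) selections, and each selection changes it by at most 2D+1. By McDiarmid's inequality, it deviates from its mean by more than Δ^{2/3} with probability at most

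$$2\exp\big(-2\Delta^{1/3}/(2D+1)^3\big)\le\exp(-\Delta^{1/4}).$$

Each selection affects the degrees of at most 2(2D+1) vertices, so each of these events is mutually independent of all but at most Δ² others. By the Local Lemma we may choose G′ so that all degrees are at most Δ^{5/6}+Δ^{2/3}, and all high vertices have degree at least Δ^{5/6}−Δ^{0.7}.

By Vizing's theorem, G′ splits into ⌊Δ^{5/6}+Δ^{2/3}⌋+1 matchings. A uniformly random one of them leaves a given high vertex uncovered with probability at most 2Δ^{0.7−5/6} ≤ 1/(2D). By Lemma 8, some matching M of G′ covers an end of every edge of F.

Give all edges of M the reserved colour. The colouring remains proper. Let uv ∈ E(H).

- If M covers neither end, then uv ∉ E(F), and u and v remain distinguished.
- If M covers exactly one end, the reserved colour distinguishes them.
- If M covers both ends, they are distinguished because the covering edges, possibly equal, do not clash. ∎

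### Proof of Theorem 1

As in [8, 9], most conflicts between vertices of low degree can be left until the end. Let H₀ consist of the edges of G whose ends have equal degrees. Only these edges need attention. Obtain H from H₀ by deleting the edges of every component that has at least two edges and whose vertices have G-degree less than L.

Since G has no isolated edge, Theorem 4 applies with r = K = 1. Among the (Δ+2)-colourings that distinguish H, choose one with the fewest undistinguished edges of H₀.

Suppose uv is such an edge. It lies in a deleted component, so we may assume that uw ∈ E(H₀) for some w ≠ v. At most 2L² colours appear at u, w and their H₀-neighbours. Recolour uw with any other colour.

Only the palettes of u and w change. Every edge of H₀ at u or w, other than uw, is now distinguished, and the status of uw is unchanged. This contradicts the choice of colouring. ∎

### Proof of Theorem 2

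Let H join vertices of equal degree at distance at most r. It has maximum degree at most Δ^r, so Theorem 4 gives the upper bound.

For sharpness when r = 1, take K_{Δ+1} with Δ odd. With Δ+1 colours, each vertex misses exactly one colour, and each colour is missed by an even number of vertices. So two vertices have the same palette.

For r ≥ 2, there are graphs of arbitrarily large maximum degree Δ and diameter at most r with at least (c_r−o(1))Δ^r vertices, where c_r > 1/r!. For r = 2 and r = 3, polarity graphs of projective planes and generalised quadrangles give c_r = 1. For r ≥ 4, de Bruijn graphs give c_r = 2^{−r}. See [10] for these constructions.

Embed such a graph in a Δ-regular graph. With Δ+r colours there are only $\binom{\Delta+r}{r}=(1+o(1))\Delta^r/r!$ possible palettes, which is too few. ∎

## 6. Constant minimum degree

**Proposition 9.** Fix r and K. There is d₀ such that the following holds for large Δ. Let all degrees of G lie between d₀ and Δ, and let H be any graph on V(G) of maximum degree at most KΔ^r. Then some proper edge colouring of G with Δ+r+10 colours distinguishes the ends of every edge of H.

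We use a standard splitting fact:

(†) For θ ∈ [0,1], every graph has a spanning subgraph in which the degree of each vertex v differs from θd(v) by less than 2.

To see this, orient the edges arbitrarily. The in-degree and out-degree constraints form the incidence matrix of a bipartite graph, which is totally unimodular. So the constant edge weight θ can be rounded to 0 or 1 while changing each in-degree and each out-degree by less than 1.

*Proof of Proposition 9.* Choose b = 2^ℓ with Δ/16 < b ≤ Δ/8. Given a graph of maximum degree at most Δ′, apply (†) with θ = (b−2)/Δ′. This removes a subgraph of maximum degree at most b−1 and leaves maximum degree at most Δ′−b+3.

Doing this three times splits G into G₁, G₂, G₃, each of maximum degree at most b−1, and a remainder G₀ of maximum degree at most Δ−3b+9. Each θ used lies between 1/17 and 1/4. So, for large d₀, every vertex v has degree at least d(v)/40 in each of the four parts.

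We use disjoint colour sets: b colours for each of G₁, G₂, G₃, and Δ−3b+r+10 colours for G₀. It suffices to distinguish each edge of H in one of the parts. We may therefore assume that the ends of every edge of H have equal degrees in each part.

Apply Theorem 4 to G₀, with degree bound Δ−3b+9 and constant 2^rK. This distinguishes all edges of H whose ends have G-degree at least 40L. From now on we consider only vertices whose G-degree d satisfies d₀ ≤ d < 40L.

**Colouring G₁: few conflicts remain at each vertex.** Start with any b-colouring. We apply Lemma 7 with P empty and with one test for each vertex u, supported on u and its H-neighbours. The factor in that lemma is at most exp(C₁log²Δ), where C₁ depends only on r and K.

For a vertex u of G-degree d, put

s = s_d = 2 + ⌈400C₁(log Δ)/d⌉.

Its test is the sum, over all s-sets of H-neighbours of u and all colour sets B, of the indicator that u and these s vertices all have G₁-palette B.

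These vertices have a common G₁-degree a with d/40 ≤ a < 40L. By (1), each possible palette has probability at most (2a/b)^a ≤ Δ^{−d/80}. Apply Cauchy–Schwarz to two of the s+1 factors and this bound to the others. For large d₀, the weight is at most

$$(K\Delta^r)^s\,\Delta^{-d(s-1)/160}\le\Delta^{-ds/400}<\exp(-C_1\log^2\Delta).$$

So we can make every test less than 1, and hence zero. Let F consist of the edges of H that are still undistinguished. Every vertex of G-degree d has F-degree less than s_d.

**Colouring G₂: the conflicts become a pairing.** Identify the b colours with 𝔽₂^ℓ, with standard basis e₁,…,e_ℓ, and start with any proper colouring. In round t = 1,…,ℓ we switch some Kempe paths whose two colours differ by e_t. This changes only the t-th coordinates of edge colours.

Let λ_t(v) ∈ 𝔽₂ be the sum of the t-th coordinates of the colours at v. It does not change after round t. Vertices with different λ_t at the end of that round are therefore permanently distinguished, and we delete any edge of F between them.

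Call v *mobile* in round t if its palette at the start of the round is not invariant under adding e_t.

*Claim 1. A vertex of G-degree d is immobile in at most log₂ d rounds.*

Let n_t be the number of distinct prefixes of length t among the colours at v after round t, with n₀ = 1. Then n_{t−1} ≤ n_t ≤ d. If v is immobile in round t, its palette is unchanged in that round and n_t = 2n_{t−1}. The claim follows.

*Claim 2. Given disjoint triples of vertices that are mobile in round t, we can make λ_t nonconstant on every triple.*

Form a multigraph on the mobile vertices by joining the ends of each Kempe path available in round t. Every component has at least two vertices. Switching a path changes λ_t at its two ends and nowhere else. Using a spanning tree, we can therefore prescribe λ_t on all vertices of a component except any chosen one.

List the mobile vertices component by component, with one rule. If the last vertex of a component is the second listed vertex of its triple, begin the next component with the third vertex of that triple. Now in each triple, the second or third listed vertex is not last in its component.

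Assign the values in the listed order. Only the last value in each component is forced. So in every triple we can make the second or third value differ from the first. This proves Claim 2.

There are no edges of F between vertices of different G-degrees. We treat each degree d on its own schedule, and in each round we apply Claim 2 to the triples from all schedules together.

Take any family of vertex-disjoint two-edge paths in the current graph F, on vertices of G-degree d. By Claim 1, among any ⌊3 log₂ d⌋+1 consecutive rounds, each path has a round in which all three of its vertices are mobile. By Claim 2, in this many rounds we can delete at least one edge from every path in the family. Call this a *batch*.

Suppose the current F-degrees of these vertices are at most k, where k is even. At each vertex, pair up its F-edges into two-edge paths centred there, leaving at most one edge unpaired. Each vertex lies in at most 3k/2 of these paths. So the paths can be greedily divided into at most 5k families of vertex-disjoint paths. After the corresponding batches, all these degrees are at most k/2.

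Start with k equal to the least power of two that is at least s_d. At most 20s_d batches reduce the maximum degree to at most 1. The number of rounds needed is at most

$$20\Big(3+\frac{400C_1\log\Delta}{d}\Big)(3\log_2d+1).$$

This is at most ℓ for all d with d₀ ≤ d < 40L, provided d₀ and then Δ are large. The edges left in F thus form a pairing.

**Colouring G₃.** All G₃-degrees are less than b, and the paired vertices have G₃-degrees between 2 and b−3. Vizing's theorem and Lemma 5 give a b-colouring that distinguishes all remaining pairs. ∎

### Proof of Theorem 3

Let H join all pairs at distance at most r. Since Δ ≥ δ₀, choosing δ₀ large makes Δ large. Proposition 9 gives the edge bound.

For the total bound we use the theorem of Molloy and Reed [11]. It is usually quoted as χ″(G) ≤ Δ+O(1). We need the form given by their proof, which starts from an arbitrary edge colouring. Nothing else in this paper depends on it.

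**Theorem (Molloy and Reed).** There is an absolute integer constant C₀ with the following property. Let D be sufficiently large, and let a D-regular graph be properly edge coloured with D+1 colours. Then it has a proper vertex colouring with the same colours such that the *reject edges*, those having the colour of one of their ends, form a graph of maximum degree at most C₀.

The same conclusion holds for any graph of maximum degree less than q that is properly edge coloured with q colours, when q is large. Indeed, take two copies of the coloured graph, and join each vertex of degree less than q−1 to its copy by an edge of a colour they both miss. Repeating this embeds the coloured graph in a (q−1)-regular one.

Put m = 2C₀+3. By repeated use of (†), split G into m spanning subgraphs in each of which every vertex v has degree within 2m of d(v)/m. Apply Proposition 9 to each part, with the same H, with K = m^r, and with degree bound ⌈Δ/m⌉+2m. Use disjoint colour sets for the parts.

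This gives a proper edge colouring of G from a set of q colours, where

Δ < q ≤ Δ + m(2m+r+11).

The palettes of any two vertices at distance at most r differ in at least m colours.

Add the vertex colouring given by the Molloy–Reed theorem. By Vizing's theorem, recolour the reject edges properly with C₀+1 new colours. The result is a proper total colouring with Δ+O(r) colours, where the implicit constant is absolute.

Among the old colours, each palette loses at most C₀ elements and gains at most one. Since m > 2(C₀+1), all vertices at distance at most r remain distinguished. ∎

## References

1. R. Aharoni and E. Berger, The intersection of a matroid and a simplicial complex, *Trans. Amer. Math. Soc.* 358 (2006), 4895–4917.
2. P. N. Balister, E. Győri, J. Lehel and R. H. Schelp, Adjacent vertex distinguishing edge-colorings, *SIAM J. Discrete Math.* 21 (2007), 237–250.
3. P. N. Balister, A. Kostochka, H. Li and R. H. Schelp, Balanced edge colorings, *J. Combin. Theory Ser. B* 90 (2004), 3–20.
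4. T. Coker and K. Johannson, The adjacent vertex distinguishing total chromatic number, *Discrete Math.* 312 (2012), 2741–2750.
5. J. Edmonds and D. R. Fulkerson, Transversals and matroid partition, *J. Res. Nat. Bur. Standards* 69B (1965), 147–153.
6. H. Finner, A generalization of Hölder's inequality and some probability inequalities, *Ann. Probab.* 20 (1992), 1893–1901.
7. P. E. Haxell, A note on vertex list colouring, *Combin. Probab. Comput.* 10 (2001), 345–347.
8. H. Hatami, Δ+300 is a bound on the adjacent vertex distinguishing edge chromatic number, *J. Combin. Theory Ser. B* 95 (2005), 246–256.
9. G. Joret and W. Lochet, Progress on the adjacent vertex distinguishing edge colouring conjecture, arXiv:1804.06104.
10. M. Miller and J. Širáň, Moore graphs and beyond: a survey of the degree/diameter problem, *Electron. J. Combin.*, Dynamic Survey DS14.
11. M. Molloy and B. Reed, A bound on the total chromatic number, *Combinatorica* 18 (1998), 241–280. See also their book *Graph Colouring and the Probabilistic Method*, Springer, 2002, Chapters 17–18.
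12. J. Przybyło, Distant set distinguishing edge colourings of graphs, arXiv:1508.05024.
13. J. Przybyło, Distant set distinguishing total colourings of graphs, arXiv:1508.05834.
14. Z. Zhang, L. Liu and J. Wang, Adjacent strong edge coloring of graphs, *Appl. Math. Lett.* 15 (2002), 623–626.
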